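# Almost sharp ℓ^p bounds for discrete singular Radon transforms

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every discrete singular Radon transform has $\ell^p$ norm $O(p^*\log p^*)$, where $p^*=\max(p,p')$. This is optimal up to the logarithm. As $p\to1$, the same bound holds for maximal truncations and for Bourgain's maximal function. Consequently, the polynomial pointwise ergodic theorem holds in $L\log L\log\log L$. The proof replaces the Ionescu–Wainger multiplier theorem by an arithmetic Calderón–Zygmund decomposition.

## 1. Introduction

Let $\mathcal P:\mathbb Z^k\to\mathbb Z^{d_0}$ be a nonconstant polynomial map of degree at most $D$. Let $K\in C^1(\mathbb R^k\setminus\{0\})$ satisfy
$$|y|^k|K(y)|+|y|^{k+1}|\nabla K(y)|\le1\quad(|y|\ge1),\qquad \sup_{U\ge1}\Big|\int_{1\le|y|\le U}K\Big|\le1 .$$
For finitely supported $f$ put
$$Tf(x)=\sum_{y\ne0}f(x-\mathcal P(y))K(y),\qquad T_*f(x)=\sup_{U\ge1}\Big|\sum_{0<|y|\le U}f(x-\mathcal P(y))K(y)\Big|,$$
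$$A_*f(x)=\sup_{U\ge1}U^{-k}\sum_{|y|\le U}|f(x-\mathcal P(y))|.$$

### Previous results

Ionescu and Wainger [IW] proved that $\|T\|_{\ell^p\to\ell^p}\le C_p$ for $1<p<\infty$, uniformly in the coefficients of $\mathcal P$. This is the main theorem of [M], where Mirek reproves it with square functions. The bounds for $A_*$ and $T_*$ are due to Bourgain [B] and Mirek–Stein–Trojan [MST1]. Variational and jump inequalities followed in [MST2, MSZ]. The underlying multiplier theorem has been sharpened by Tao [Ta] and in [KMPWW, KMSZ, Sł].

These results do not determine how $C_p$ grows. The most explicit estimate I know for a nonlinear polynomial orbit is due to Mousavi [Mo]. He deduces from Tao's theorem the bound $\exp(Cp'\log p')$ for a related operator, the maximal function along squares of primes. Polynomial growth is known for averages along the primes themselves [Tr]. I know of no earlier bound polynomial in $p^*$ for the Hilbert transform along $(y,y^2)$, or for the maximal function along the squares. At $p=1$, the ergodic theorem along the squares is false [BM].

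### New results

**Theorem 1.** There is $C=C(k,D)$ such that, with $p'=p/(p-1)$ and $p^*=\max(p,p')$,
$$\|Tf\|_p\le C\,p^*\log p^*\,\|f\|_p\qquad(1<p<\infty),$$
$$\|T_*f\|_p+\|A_*f\|_p\le C\,p'\log p'\,\|f\|_p\qquad(1<p\le2).$$

The power of $p^*$ cannot be lowered. Take $K(y)=1/(2y)$ and $\mathcal P(y)=(y,\dots,y^D)$. By transference to the first coordinate, $\|T\|_{p\to p}$ is at least the norm of convolution with $K$ on $\ell^p(\mathbb Z)$. Testing on a point mass and using duality shows that this norm is at least $cp^*$.

**Corollary 2.** Let $(\sigma^z)_{z\in\mathbb Z^{d_0}}$ be a measure-preserving action on a probability space $(\Omega,\mu)$. Suppose that
$$\int_\Omega|f|\log(e+|f|)\log\log(e^e+|f|)\,d\mu<\infty .$$
Then the averages $N^{-k}\sum_{y\in\{1,\dots,N\}^k}f(\sigma^{\mathcal P(y)}\omega)$ converge almost everywhere, and their maximal function is integrable.

I do not know whether the factor $\log p^*$ in Theorem 1, or the iterated logarithm in Corollary 2, can be removed.

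### Method and credit

We remove from $f$ the pieces that are unusually dense on a residue class inside a box. Each piece is rescaled and treated by induction on its density. The remainder satisfies an $\ell^2$ estimate that gains the full density (Proposition 6).

Several ideas come from earlier work.

- The circle method decomposition and Lemma 5 go back to Bourgain [B].
- The use of $L^2$ estimates inside Calderón–Zygmund decompositions for rough operators follows [Ch, STW].
- Passing to progressions until no density increment remains is suggested by global hypercontractivity [KLLM] and its arithmetic form in [GS].
- The orthogonality in Lemma 7 is of the kind used in [IW].

Implied constants depend only on $k$ and $D$. We write $e(t)=e^{2\pi it}$ and $\hat f(\xi)=\sum_xf(x)e(\xi\cdot x)$. As an integer variable, $\ell$ denotes a prime.

## 2. The main estimate

Let $\Gamma=\{\gamma\in\mathbb N_0^k:1\le|\gamma|\le D\}$, $d=\#\Gamma$ and $\nu=\sum_{\gamma\in\Gamma}|\gamma|$. Put
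$$P_0(y)=(y^\gamma)_{\gamma\in\Gamma},\qquad t\circ x=(t^{|\gamma|}x_\gamma)_{\gamma\in\Gamma},\qquad|\xi|_*=\max_\gamma|\xi_\gamma|^{1/|\gamma|}.$$

An *admissible family* consists of a finite set of real scales $\mathcal D=\{N_1,2N_1,\dots,2^nN_1\}\subset[1,\infty)$ and functions $K_N\in C^1(\mathbb R^k)$, $N\in\mathcal D$, such that
$$\operatorname{supp}K_N\subset[-N-1,N]^k,\quad|K_N|\le N^{-k},\quad|\nabla K_N|\le N^{-k-1},\quad\int K_N=0 .$$
For finitely supported $f:\mathbb Z^d\to\mathbb C$ define
$$S_Nf(x)=\sum_yf(x-P_0(y))K_N(y),\qquad S_*f=\max_U\Big|\sum_{N\in\mathcal D,\ N\le U}S_Nf\Big|.$$
Each $S_N$ has norm $O(1)$ on every $\ell^p$.

The class is closed under rescaling. If $Q\le\min\mathcal D$ is a positive integer and $b\in\{0,\dots,Q-1\}^k$, the functions $K^b_{N/Q}(z)=Q^kK_N(Qz+b)$ form an admissible family with scales $\mathcal D/Q$. Moreover,
$$S_Nf(x)=Q^{-k}\sum_b\sum_zf(x-P_0(Qz+b))K^b_{N/Q}(z).\tag{1}$$

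**Theorem 3.** For every admissible family, $\|S_*f\|_2\lesssim\|f\|_2$. If $|f|\le1$ and $L\ge2$, then
$$\sum_x\big(S_*f(x)-e^{-L}\big)_+\lesssim L\log L\,\|f\|_1.\tag{2}$$

We prove this in Sections 3–6 and deduce Theorem 1 and Corollary 2 in Section 7.

## 3. Standard tools

For $\theta\in(\mathbb Q/\mathbb Z)^d$, let $q(\theta)$ be its order. With $q=q(\theta)$, set
$$G(\theta)=q^{-k}\sum_{y\bmod q}e(\theta\cdot P_0(y)).$$
Also set
$$m_N(\xi)=\sum_ye(\xi\cdot P_0(y))K_N(y),\qquad\Phi_N(\xi)=\int e(\xi\cdot P_0(y))K_N(y)\,dy .$$

Fix $\kappa=1/(20D)$. There is $\delta=\delta(k,D)\in(0,1)$ for which the following known estimates hold.

*Weyl's inequality* [SW1, Proposition 3]. If $|\xi_\gamma-a/q|\le q^{-2}$ for some $\gamma$, with $(a,q)=1$ and $N^{\kappa/d}\le q\le N^{|\gamma|-\kappa/d}$, then $|m_N(\xi)|\lesssim N^{-\delta}$.

*Decay estimates.* We have
$$|G(\theta)|\lesssim q(\theta)^{-\delta},\qquad|\Phi_N(\eta)|\lesssim\min\big(N|\eta|_*,(N|\eta|_*)^{-1}\big)^\delta.\tag{3}$$
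Both are recorded in [M, §3.1]. The second combines van der Corput's estimate [SW2, Proposition 2.1] with $\int K_N=0$.

Dirichlet's theorem in each coordinate, followed by Weyl's inequality, gives
$$|m_N(\xi)|\lesssim N^{-\delta}\quad\text{unless }\xi=\theta+\eta\text{ with }q(\theta)\le N^\kappa,\ |\eta|_*\le N^{\kappa-1}.\tag{4}$$
Splitting $y$ into classes modulo $q(\theta)$ and comparing each sum with an integral gives
$$m_N(\theta+\eta)=G(\theta)\Phi_N(\eta)+O(N^{-1/2})\quad\text{if }q(\theta)\le N^{2\kappa},\ |\eta|_*\le2N^{\kappa-1}.\tag{5}$$
Indeed, the error is $O(q(\theta)N^{D\kappa-1})$.

We need square-root cancellation at primes.

**Lemma 4.** There is $C_0=C_0(k,D)\ge1$ such that $|G(\theta)|^2\le\rho(q(\theta))$, where $\rho$ is the multiplicative function with
$$\rho(\ell)=\min(1,C_0/\ell),\qquad\rho(\ell^v)=\min\big(1,C_0\ell^{-\max(2,\delta v)}\big)\quad(v\ge2).$$

*Proof.* By the Chinese remainder theorem we may assume that $\theta=a/\ell^v$ with $a\not\equiv0\pmod\ell$. In view of (3) and $|G|\le1$, it suffices to prove, for $\ell>D$, that $|G|\le D\ell^{-1/2}$ if $v=1$ and $|G|\le D/\ell$ if $v\ge2$. The polynomial $F=a\cdot P_0$ has degree $n\in[1,D]$ modulo $\ell$.

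Let $v=1$. Choose a direction in $\mathbb F_\ell^k$ where the top homogeneous part of $F$ is nonzero. On each line in that direction $F$ has degree $n$, so the exponential sum over the line has modulus at most $(n-1)\sqrt\ell$ by Weil's bound [W].

Let $v\ge2$. Replace $y$ by $y+\ell^{v-1}z$ and average over $z$. This bounds $|G|$ by the proportion of $y$ with $\nabla F(y)\equiv0\pmod\ell$. Some partial derivative of $F$ is a nonzero polynomial modulo $\ell$, so that proportion is at most $D/\ell$. ∎

**Lemma 5.** Let $X\ge2$, $0<r_0\le(4X^2)^{-1}$ and $r_n=2^{-n}r_0$. Let $\Pi_n$ be the Fourier projection onto $\{\theta+\eta:q(\theta)\le X,\ |\eta|_*\le r_n\}$. Then
$$\big\|\sup_{n\ge0}|\Pi_ng|\big\|_2\lesssim\log X\,\|g\|_2.\tag{6}$$
For any finite increasing sequence of sets $E_0\subset E_1\subset\cdots$,
$$\sum_n\|(\Pi_n-\Pi_{n+1})(f1_{E_n})\|_2^2\lesssim(\log X)^2\|f\|_2^2.\tag{7}$$

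*Proof.* Put $Q=\lfloor X\rfloor!$ and $n_1=\lceil\log_2Q\rceil\le X^2$. The projections are nested, so the Rademacher–Menshov inequality bounds the maximum over $n\le n_1$ by $O(\log(2+n_1))\|g\|_2$.

For $n\ge n_1$ we have $r_n\le1/(4Q)$. Hence $\Pi_n=\Pi_n'\Pi_{n_1}$, where $\Pi'_n$ is defined using all $\theta\in Q^{-1}\mathbb Z^d/\mathbb Z^d$. Consider the average of $g(x-Qz)$ over $0\le z_\gamma<\lceil r_n^{-|\gamma|}/Q\rceil$. Its multiplier $a_n$ is $Q^{-1}\mathbb Z^d$-periodic, and
$$|a_n(\eta)-1_{|\eta|_*\le r_n}|\lesssim\min(|\eta|_*/r_n,\ r_n/|\eta|_*)\qquad\text{for }|\eta|_\infty\le1/(2Q).$$
The right side is square summable in $n$, uniformly in $\eta$. The averages are dominated by a composition of $d$ one-dimensional Hardy–Littlewood maximal operators. So $\sup_{n\ge n_1}|\Pi_n'g|$ has $\ell^2$ norm $O(\|g\|_2)$, which proves (6).

The left side of (7) equals $\|\sum_n(\Pi_n-\Pi_{n+1})(f1_{E_n})\|_2^2$. By telescoping, the pairing of this sum with $g$ is at most $2\sum_x|f(x)|\sup_n|\Pi_ng(x)|$. Thus (7) follows from (6). ∎

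## 4. The decomposition

Fix $L\ge L_0$, where $L_0=L_0(k,D)$ is sufficiently large, and put
$$\varepsilon=\frac1{\log L},\qquad Y=L^{32},\qquad R=e^{2L/\delta},\qquad N_0=R^{100d}.$$
No implied constant below depends on $L$. Consider an admissible family with $\min\mathcal D\ge N_0$, a finitely supported $f$ with $|f|\le1$, and a number $\alpha\ge e^{-L}$. Note that $\alpha\ge1/R$.

A *box of scale $M$* is a translate of $M\circ[0,1)^d$. A *cell* $B$ of scale $M$ and modulus $Q$ is the intersection of such a box with a coset of $Q\mathbb Z^d$ in $\mathbb Z^d$. Write $\operatorname{vol}B=M^\nu Q^{-d}$.

Call a function $h$ *$N$-light* if
$$\sum_{x\in B}|h(x)|\le2\alpha(2^jQ)^\varepsilon\operatorname{vol}B\tag{8}$$
for every cell $B$ of scale $2^{-j}N$ and modulus $Q$, where $j,Q$ are integers with $1\le2^j\le R$ and $1\le Q\le R$.

Start with $f$ and go through $\mathcal D$ from the largest scale to the smallest. At stage $N$, as long as the current function violates (8) on some cell $B$, remove its restriction $h_B$ to $B$. The stage terminates because $f$ has finite support. Let $f_N$ be the function that remains.

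Then $f_N$ is $N$-light, and $f_N=f1_{E_N}$ with $E_N$ increasing in $N$. The *pieces* $h_B$ are restrictions of $f$ to disjoint sets. Let $N_B$ be the stage at which $h_B$ was removed, and let $j_B,Q_B$ be the parameters of its cell. Then
$$\alpha_B\operatorname{vol}B<\|h_B\|_1\le2^d\operatorname{vol}B,\qquad\text{where }\alpha_B=2\alpha(2^{j_B}Q_B)^\varepsilon.\tag{9}$$
The upper bound holds because every side of the box has length at least $N_0/R\ge Q_B$.

Since $f=f_N+\sum_{N_B\ge N}h_B$, we have
$$S_*f\le W+\sum_B\max_{U\le N_B}\Big|\sum_{N\le U}S_Nh_B\Big|,\qquad W:=\max_U\Big|\sum_{N\le U}S_Nf_N\Big|.\tag{10}$$

**Proposition 6.** We have $\|W\|_2^2\lesssim(\log L)^2\,\alpha\,\|f\|_1$.

## 5. Proof of Proposition 6

### 5.1. Energy near rationals

In §§5.1–5.3, fix $j\in\mathbb Z$ with $2^{|j|}\le R$. Put $\beta=2^{\varepsilon|j|}\alpha$ and
$$\mathcal E_\theta=\sum_{N\in\mathcal D}\int_{2^{j-1}<N|\eta|_*\le2^j}|\hat f_N(\theta+\eta)|^2\,d\eta,\qquad\mathcal E(q)=\sum_{q(\theta)=q}\mathcal E_\theta .$$
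Write $M=M(N)=2^{-j}N$, and let $\varphi_M(x)=M^{-\nu}e^{-\pi|M^{-1}\circ x|^2}$. Its Euclidean Fourier transform is $\hat\varphi_M(\eta)=e^{-\pi|M\circ\eta|^2}$.

Tile $\mathbb R^d$ by boxes of scale $M$, subdivide them into boxes of scale $N$ if $j<0$, and apply (8). This gives
$$Q^d\sum_{y\in x+Q\mathbb Z^d}|f_N(y)|\,\varphi_M(t-y)\lesssim Q^\varepsilon\beta\qquad(x,t\in\mathbb Z^d,\ Q\le R).\tag{11}$$

The function $\hat\varphi_M-\hat\varphi_{2M}$ is nonnegative, and it is $\gtrsim1$ where $1/2<M|\eta|_*\le1$. Set $f_{N_1/2}=0$, where $N_1=\min\mathcal D$. Summation by parts, dropping a nonpositive boundary term, yields
$$\mathcal E_\theta\lesssim\sum_N\int_{\mathbb R^d}\hat\varphi_M(\eta)\big(|\hat f_N(\theta+\eta)|^2-|\hat f_{N/2}(\theta+\eta)|^2\big)\,d\eta.$$

Put $\Delta_N=f_N-f_{N/2}$ and $g_N=f_N+f_{N/2}$. Then $|g_N|\le2|f_N|$ and $\sum_N\|\Delta_N\|_1\le\|f\|_1$. The difference of squares above is $\operatorname{Re}(\hat g_N\overline{\hat\Delta_N})$. Expanding the Fourier transforms, we obtain for every finite set $\Theta$ of rationals
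$$\sum_{\theta\in\Theta}\mathcal E_\theta\lesssim\sum_N\sum_x|\Delta_N(x)|\,|u_N(x)|,\tag{12}$$
where
$$u_N(x)=\sum_{\theta\in\Theta}\sum_yg_N(y)\,e(\theta\cdot(y-x))\,\varphi_M(x-y).$$

Taking $\Theta=Q^{-1}\mathbb Z^d/\mathbb Z^d$ and using (11), we get
$$\sum_{q\mid Q}\mathcal E(q)\lesssim Q^\varepsilon\beta\|f\|_1\qquad(Q\le R).\tag{13}$$

### 5.2. Large primes

**Lemma 7.** Let $Q\le R$ and $Y\le X\le2R$. Let $\mathcal S$ be the set of squarefree $q\in(X/2,X]$ that are coprime to $Q$, satisfy $Qq\le R$, and have all prime factors greater than $Y$. Then
$$\sum_{q\in\mathcal S}\mathcal E(Qq)\lesssim Q^\varepsilon X^{3/4}\beta\|f\|_1 .$$

*Proof.* For $q\in\mathcal S$, let $\Theta(q)$ consist of those $\theta$ whose order is a multiple of $q$ and a divisor of $Qq$. These sets are disjoint. We apply (12) to their union $\Theta$, which has at most $R^{d+1}$ elements.

*Step 1: a moment estimate.* Fix $N$. Let $I$ be a lattice cube with $H=\lceil R^{85d}\rceil$ points on each side, and fix $t\in I$. Define
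$$F_q(x)=\sum_{\theta\in\Theta(q)}\sum_yg_N(y)\,e(\theta\cdot(y-x))\,\varphi_M(t-y).$$
By Möbius inversion, $\sum_{\theta\in\Theta(q)}e(\theta\cdot z)$ is a signed sum of the functions $(Qm)^d1_{Qm\mathbb Z^d}(z)$ over $m\mid q$. There are at most $X^{\log2/\log Y}$ such $m$. So (11) gives
$$\|F_q\|_\infty\le\Sigma:=C\,Q^\varepsilon X^{1/16}\beta .$$

Let $r$ be the least positive integer with $X^r\ge R^{8d+12}$. Then $X^r\le2R^{8d+13}$, and hence $QX^{4r}\lesssim H$. Also $r\lesssim L$, so $2r\le L^2=Y^{1/16}$.

Expand $|\sum_qF_q|^{2r}$ into terms indexed by $(q_1,\dots,q_{2r})$. Each term has a period at most $QX^{2r}$ in every coordinate. Its average on $I$ therefore differs from its mean over a full period by $O(\Sigma^{2r}QX^{2r}/H)$. There are at most $X^{2r}$ terms, so these errors total $O(\Sigma^{2r})$.

Suppose a prime $\ell$ divides exactly one $q_i$. Every frequency of $F_{q_i}$ has order divisible by $\ell$, and no frequency of the other factors does. Hence the mean of that term is zero.

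For each remaining term, $n=q_1\cdots q_{2r}\le X^{2r}$ is a powerful number, so it has the form $a^2b^3$. There are at most $\zeta(3/2)X^r\le3X^r$ such $n$. Each has at most $2r\log X/\log Y$ prime factors, counted with multiplicity. It therefore arises from at most
$$(2r)^{2r\log X/\log Y}\le X^{r/8}$$
tuples. Consequently, with a constant independent of $r$,
$$H^{-d}\sum_{x\in I}\Big|\sum_{q\in\mathcal S}F_q(x)\Big|^{2r}\lesssim\Sigma^{2r}X^{9r/8}.$$
By Chebyshev's inequality, the proportion of $x\in I$ with $|\sum_qF_q(x)|>\Sigma X^{11/16}$ is $O(X^{-r/4})=O(R^{-2d-3})$.

*Step 2: the exceptional set.* For $x\in I$,
$$\Big|u_N(x)-\sum_qF_q(x)\Big|\le2R^{d+1}\sum_y|\varphi_M(x-y)-\varphi_M(t-y)|\lesssim R^{d+1}\frac HM\lesssim\frac1R\le\beta,$$
since $M\ge N_0/R$. For a suitable constant $C'$, define
$$Z_N=\{x:|u_N(x)|>C'Q^\varepsilon X^{3/4}\beta\}.$$
Step 1 shows that $Z_N$ has density $O(R^{-2d-3})$ in every cube $I$ as above. By covering, every box $\mathcal B$ of scale $M'\ge N_0/R$ satisfies
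$$\#(Z_N\cap\mathcal B)\lesssim R^{-2d-3}(M')^\nu.\tag{14}$$

*Step 3: summing over scales.* The points $x\notin Z_N$ contribute $O(Q^\varepsilon X^{3/4}\beta\|f\|_1)$ to (12). On $Z_N$ we use the trivial bounds
$$|u_N(x)|\lesssim R^{d+1}\sum_y|f(y)|\varphi_M(x-y)\lesssim R^{d+1}.$$

For $N=N_1$, (14) gives $\sum_{x\in Z_N}\varphi_M(x-y)\lesssim R^{-2d-3}$ for all $y$. So the contribution of this scale is $O(R^{-1}\|f\|_1)$.

For $N>N_1$, the function $\Delta_N$ is the sum of the pieces removed at stage $N/2$. By (9), the box containing such a piece has volume
$$Q_B^d\operatorname{vol}B\le R^d\alpha^{-1}\|h_B\|_1\le R^{d+1}\|h_B\|_1.$$
By (14), the piece contributes $O(R^{d+1}R^{-2d-3}R^{d+1}\|h_B\|_1)$. Summing over all pieces gives $O(R^{-1}\|f\|_1)$. Since $R^{-1}\le\beta$, the lemma follows. ∎

### 5.3. Summing over denominators

**Lemma 8.** We have $\sum_{q\le R}\rho(q)q^\varepsilon\mathcal E(q)\lesssim\beta\|f\|_1$.

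*Proof.* Let $\mathcal H$ be the set of positive integers in which no prime $\ell>Y$ occurs with exponent exactly one. Choose independent random integers $V_\ell\ge0$ with
$$\mathbb P(V_\ell\ge v)=\rho(\ell^v),$$
except that $\mathbb P(V_\ell\ge1)=\rho(\ell^2)$ when $\ell>Y$. By Borel–Cantelli, $\mathbf Q=\prod_\ell\ell^{V_\ell}$ is almost surely finite. For $q\in\mathcal H$ we have $\mathbb P(q\text{ divides }\mathbf Q)=\rho(q)$.

Put $s_\ell=\sum_{v\ge1}(2v+1)\ell^{6\varepsilon v}\,\mathbb P(V_\ell\ge v)$. Since $\varepsilon$ is small, the terms with $v>3/\delta$ total $O(\ell^{-2})$. For the other terms we use $\ell^\varepsilon\le e^{32}$ when $\ell\le Y$, and $18\varepsilon/\delta\le1/2$ when $\ell>Y$. This gives
$$s_\ell\lesssim\ell^{-1}\quad(\ell\le Y),\qquad s_\ell\lesssim\ell^{-3/2}\quad(\ell>Y).$$
Let $\tau$ be the divisor function. Summation by parts and Mertens' estimates yield
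$$\mathbb E\,\mathbf Q^{6\varepsilon}\le\prod_\ell(1+6\varepsilon s_\ell\log\ell)\le e^{O(\varepsilon\log Y)}\lesssim1,$$
$$\mathbb E\,\tau(\mathbf Q)^2\le\prod_\ell(1+s_\ell)\le(\log L)^{O(1)}.$$
By Cauchy–Schwarz, $\mathbb E\,\tau(\mathbf Q)\mathbf Q^{3\varepsilon}\le(\log L)^{O(1)}$.

Apply (13) to $\mathbf Q$ when $\mathbf Q\le R$. When $\mathbf Q>R$, apply it to each divisor $q\le R$ separately. We obtain
$$\sum_{q\in\mathcal H,\ q\le R}\rho(q)q^\varepsilon\mathcal E(q)\le\mathbb E\sum_{q\mid\mathbf Q,\ q\le R}q^\varepsilon\mathcal E(q)\lesssim\big(\mathbb E\,\mathbf Q^{2\varepsilon}+R^{-\varepsilon}\,\mathbb E\,\tau(\mathbf Q)\mathbf Q^{3\varepsilon}\big)\beta\|f\|_1 .$$
The bracket is $O(1)$ because $R^{-\varepsilon}\le e^{-L/\log L}$.

Every integer outside $\mathcal H$ is uniquely a product $Qq$, where $Q\in\mathcal H$ and $q>1$ is squarefree, coprime to $Q$, and composed of primes greater than $Y$. For such $q$ we have $\rho(q)q^\varepsilon\le q^{-7/8}$, since $L$ is large. Apply Lemma 7 with $X$ ranging over the powers of two in $[Y,2R]$. These integers contribute at most a constant times
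$$\beta\|f\|_1\,Y^{-1/8}\sum_{Q\in\mathcal H}\rho(Q)Q^{2\varepsilon}\le\beta\|f\|_1\,L^{-4}\,\mathbb E\,\tau(\mathbf Q)\mathbf Q^{2\varepsilon}\lesssim\beta\|f\|_1 .\qquad∎$$

### 5.4. Completion of the proof

For $i\ge0$ and $j\in\mathbb Z$, let
$$\Theta_i=\{\theta:L^i\le q(\theta)<L^{i+1}\},\qquad\mathcal D_{ij}=\{N\in\mathcal D:\max(L^i,2^{j-1})\le N^\kappa\}.$$
If $N\in\mathcal D_{ij}$, then $L^{i+1}\le N^{2\kappa}$ and $2^j/N\le2N^{\kappa-1}\le N^{-4\kappa}/4$. For such $N$ define
$$m_{N,i,j}(\theta+\eta)=G(\theta)\Phi_N(\eta)\qquad(\theta\in\Theta_i,\ 2^{j-1}<N|\eta|_*\le2^j),$$
and set $m_{N,i,j}=0$ elsewhere. For fixed $N$, all these regions are disjoint. By (4) and (5), almost everywhere,
$$m_N=\sum_{(i,j):\,N\in\mathcal D_{ij}}m_{N,i,j}+O(N^{-\min(\delta,1/2)}).$$
Hence $W\le W'+\sum_{i,j}W_{ij}$, where $\|W'\|_2\lesssim e^{-L}\|f\|_2$ and
$$W_{ij}=\max_U\Big|\sum_{N\in\mathcal D_{ij},\ N\le U}(m_{N,i,j}\hat f_N)^\vee\Big|.$$

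Fix $(i,j)$ with $\mathcal D_{ij}\ne\emptyset$. Apply Lemma 5 with $X=L^{i+1}$ and $r_0=2^j/\min\mathcal D_{ij}$. The successive summands in $W_{ij}$ lie in the ranges of the successive projections $\Pi_n-\Pi_{n+1}$. If $g$ is their total, the partial sums are therefore $g-\Pi_ng$. By (6), (3) and Plancherel's theorem,
$$\|W_{ij}\|_2^2\lesssim(i+1)^2(\log L)^2\,2^{-2\delta|j|}\sum_{\theta\in\Theta_i}|G(\theta)|^2\sum_{N\in\mathcal D_{ij}}\int_{2^{j-1}<N|\eta|_*\le2^j}|\hat f_N(\theta+\eta)|^2d\eta.\tag{15}$$
Using (3) and (7), we get the crude bound
$$\|W_{ij}\|_2\lesssim(i+1)^2(\log L)^2(2^{|j|}L^i)^{-\delta}\|f\|_2.\tag{16}$$
The pairs with $L^{i+1}>R$ or $2^{|j|}>R$ thus contribute in total at most a constant times
$$(\log L)^2(R/L)^{-\delta/2}\|f\|_2\lesssim e^{-L/2}\|f\|_2\le(\alpha\|f\|_1)^{1/2}.$$
The same bound holds for $W'$.

For the other pairs, note that $q(\theta)^\varepsilon\ge e^i$ on $\Theta_i$. Then (15) and Lemmas 4 and 8 give
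$$\|W_{ij}\|_2\lesssim(i+1)e^{-i/2}\,2^{-(\delta-\varepsilon/2)|j|}\,(\log L)\,(\alpha\|f\|_1)^{1/2}.$$
Summing over $i$ and $j$ proves Proposition 6. ∎

The proofs of (16) and of the bound for $W'$ used only that $f_N=f1_{E_N}$ with $E_N$ increasing. Apply them with $f_N=f$ and $L=L_0$, and estimate the $O(1)$ scales below $N_0$ trivially. This proves the $\ell^2$ assertion of Theorem 3.

## 6. Induction on the density

Keep $L\ge L_0$ fixed and put $\phi(\alpha)=1+\max(0,\log_2(2^d/\alpha))$.

**Proposition 9.** There is $C_1=C_1(k,D)$ such that, for every admissible family with $\min\mathcal D\ge N_0$, every $\alpha\ge e^{-L}$, and every finitely supported $f$ with $|f|\le1$,
$$\sum_x\big(S_*f(x)-\alpha\log L\big)_+\le C_1\,\phi(\alpha)\log L\,\|f\|_1.\tag{17}$$

*Proof.* We prove (17) for all $\alpha\ge\max(e^{-L},2^{d-n})$ by induction on $n\ge0$. Perform the decomposition of Section 4. By (9), each piece satisfies $2\alpha\le\alpha_B<2^d$. So there are no pieces when $n=0$. When $n\ge1$, the induction hypothesis applies at every level $\alpha_B$.

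By Proposition 6,
$$\sum_x(W(x)-\alpha\log L)_+\le\frac{\|W\|_2^2}{\alpha\log L}\le C_2\log L\,\|f\|_1.\tag{18}$$
Here $C_2=C_2(k,D)$ is independent of $C_1$, and we take it large enough to serve in (19) below as well.

Fix a piece $h=h_B$. Write $Q=Q_B$, $j=j_B$ and $M=2^{-j}N_B$. Among the scales $N\le N_B$, at most $j+1+\log_2Q$ lie outside
$$\mathcal D'=\mathcal D\cap[QN_0,M].$$
Each of these contributes $O(\|h\|_1)$ to the $\ell^1$ norm of the corresponding term in (10).

For the scales in $\mathcal D'$, if there are any, we use (1). Their contribution is at most the average over $b$ of
$$S^b_*h(x):=\max_U\Big|\sum_{N\in\mathcal D',\ N\le U}\ \sum_zh(x-P_0(Qz+b))K^b_{N/Q}(z)\Big|.$$
By the binomial theorem,
$$P_0(Qz+b)=P_0(b)+\Lambda_bP_0(z),$$
where $\Lambda_b$ is a triangular integer matrix with diagonal entries $Q^{|\gamma|}$.

For each representative $c$ of $\mathbb Z^d/\Lambda_b\mathbb Z^d$, put $h_c(w)=h(c+\Lambda_bw)$. The function
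$$w\mapsto S_*^bh\big(c+P_0(b)+\Lambda_bw\big)$$
is exactly the maximal operator of the admissible family $(K^b_{N/Q})_{N\in\mathcal D'}$ applied to $h_c$. All scales of that family are at least $N_0$. Applying the induction hypothesis and summing over $c$ gives
$$\sum_x\big(S_*^bh(x)-\alpha_B\log L\big)_+\le C_1\phi(\alpha_B)\log L\,\|h\|_1 .$$

The support of $S^b_*h$ lies in
$$B+\{P_0(y):y\equiv b\ (\mathrm{mod}\ Q),\ |y|_\infty\le2M\}.$$
This set is contained in a single coset of $Q\mathbb Z^d$ and in a box of scale $O(M)$. It therefore has $O(\operatorname{vol}B)$ points. Since $\alpha_B\operatorname{vol}B<\|h\|_1$, we conclude that
$$\|S_*^bh\|_1\le\big(C_1\phi(\alpha_B)+O(1)\big)\log L\,\|h\|_1 .$$
Averaging over $b$ and restoring the omitted scales,
$$\Big\|\max_{U\le N_B}\Big|\sum_{N\le U}S_Nh\Big|\Big\|_1\le\Big(C_1\phi(\alpha_B)\log L+C_2(\log L+j+\log_2Q)\Big)\|h\|_1.\tag{19}$$

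The definition of $\alpha_B$ and the identity $\varepsilon\log L=1$ give
$$\phi(\alpha_B)\log L=\phi(\alpha)\log L-(\log L+j+\log_2Q).$$
Choose $C_1=2C_2$. Then the right side of (19) is at most $(C_1\phi(\alpha)-C_2)\log L\,\|h\|_1$. Sum over the pieces, using $\sum_B\|h_B\|_1\le\|f\|_1$, and add (18). By (10), this proves (17). ∎

Now consider any admissible family. It has $O(L)$ scales below $N_0$, each contributing $O(\|f\|_1)$. Taking $\alpha=e^{-L}$ in (17) for the other scales gives
$$\sum_x(S_*f(x)-e^{-L}\log L)_+\lesssim L\log L\,\|f\|_1\qquad(L\ge L_0).$$
Replacing $L$ by $2L+L_0$ yields (2) for all $L\ge2$. Theorem 3 is proved.

## 7. Proofs of Theorem 1 and Corollary 2

**Step 1: $\ell^p$ bounds for $S_*$.** We show that
$$\|S_*f\|_p\lesssim p'\log p'\,\|f\|_p\qquad(1<p\le2).\tag{20}$$
It suffices to bound the linear operators $Jf(x)=\sum_{N\le U(x)}S_Nf(x)$, uniformly in the function $U$. They are uniformly bounded on $\ell^2$.

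Let $\lambda(L)=CL\log L\ge1$ be the bound in (2). Suppose $g$ is finitely supported and $|g|\le1$. Put $F=\{|J^*g|>2\lambda(L)\}$ and $f=1_F\,J^*g/|J^*g|$. By (2),
$$2\lambda(L)\#F\le|\langle Jf,g\rangle|\le\lambda(L)\#F+e^{-L}\|g\|_1 .$$
Therefore
$$\#\{|J^*g|>2\lambda(L)\}\le e^{-L}\|g\|_1.\tag{21}$$

Now let $s=p'\ge3$ and let $g$ be any finitely supported function. Put
$$E_n=\{2^{n-1}<|g|\le2^n\},\qquad\lambda_*=1+2\sum_{i\ge0}2^{-i}\lambda(s(i+1))\lesssim s\log s.$$
Fix $m\in\mathbb Z$. For $n\le m$, apply (21) to $2^{-n}g1_{E_n}$ with $L=s(m-n+1)$. To $g1_{|g|>2^m}$ apply the $\ell^2$ bound. This gives
$$\#\{|J^*g|>2^m\lambda_*\}\lesssim\sum_{n\le m}e^{-s(m-n)}\#E_n+\sum_{n>m}4^{n-m}\#E_n .$$
Multiply by $2^{ms}$ and sum over $m$. The resulting geometric series have ratios $(2/e)^s$ and $2^{2-s}$, both at most $1/2$. Hence $\|J^*g\|_s^s\lesssim(4\lambda_*)^s\|g\|_s^s$. The range $2\le s\le3$ follows by interpolation, and duality gives (20).

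**Step 2: general polynomial maps.** We claim that (20) remains true with $P_0$ replaced by $\mathcal P$.

If $\mathcal P$ has integer coefficients, then $\mathcal P=\mathcal P(0)+\Lambda P_0$ for an integer matrix $\Lambda$. Apply (20) to $w\mapsto f(x+\Lambda w)1_{|w|_\infty\le n}$, sum the $p$-th powers over $x\in\mathbb Z^{d_0}$, divide by $(2n)^d$, and let $n\to\infty$. This is Calderón's transference argument [C], and it preserves the constant.

In general, an integer-valued polynomial of degree at most $D$ has coefficients in $\frac1{D!}\mathbb Z$. So every map $z\mapsto\mathcal P(D!\,z+b)$ has integer coefficients. Estimate the $O(1)$ scales below $D!$ trivially and split the others as in (1), with $Q=D!$.

**Step 3: the operators in Theorem 1.** Take a smooth $\chi$ with $1_{|y|\le1/2}\le\chi\le1_{|y|\le1}$. Put
$$\psi_n(y)=\frac{2^{-nk}\chi(2^{-n}y)}{\int\chi}.$$
Up to a constant factor, the kernels $\psi_n-\psi_{n-1}$, $n\ge1$, are admissible at the scales $2^n$. Apply Step 2 to $|f|$, telescope, and let the number of scales tend to infinity. This gives the bound for $A_*$.

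For $n\ge1$ put
$$K^{(n)}(y)=K(y)\big(\chi(2^{-n}y)-\chi(y/2)\big),\qquad c_n=\int K^{(n)}.$$
The hypotheses on $K$ give $c_n=O(1)$. Up to a constant factor, the kernels
$$(K^{(n)}-c_n\psi_n)-(K^{(n-1)}-c_{n-1}\psi_{n-1}),\qquad n\ge2,$$
are admissible. Every truncation of $Tf$ differs from one of the corresponding partial sums by $O(A_*f)$. This proves the bound for $T_*$, and hence for $T$, when $p\le2$. The adjoint of $T$ is the operator associated with $(-\mathcal P,\overline K)$, so duality gives the range $p\ge2$. Theorem 1 is proved. ∎

**Proof of Corollary 2.** We use Yano's extrapolation argument [Y]. Let $\mathcal A$ be the maximal function of the ergodic averages. By Theorem 1 and transference [C], its $L^p(\mu)$ norm is $O(p'\log p')$ for $1<p\le2$.

For $m\ge2$, let $E_m=\{e^{m-1}<|f|\le e^m\}$ and take $p'=m$. Then
$$\|\mathcal A1_{E_m}\|_1\lesssim m\log m\,\mu(E_m)^{1-1/m}\le e^2m\log m\,\big(\mu(E_m)+e^{-2m}\big).$$
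Multiplying by $e^m$ and summing gives
$$\|\mathcal Af\|_1\lesssim1+\int|f|\log(e+|f|)\log\log(e^e+|f|)\,d\mu .$$
Apply this to $tf1_{|f|>n}$, and let first $n\to\infty$ and then $t\to\infty$. It follows that $\|\mathcal A(f1_{|f|>n})\|_1\to0$. The averages of the bounded function $f1_{|f|\le n}$ converge almost everywhere by the polynomial ergodic theorem [B, MST2]. Hence so do the averages of $f$. ∎
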